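\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Red}{Red}

\begin{document}

\title{Boundary divisors of the unit tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}


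\begin{abstract}
We construct components of the boundary of the orbit of the $n\times n\times n$ unit tensor, indexed by graphs. For large $n$ the boundary is reducible, and in fact it has at least $n^{cn}$ components, where $c>0$ is an absolute constant. The same bound holds for the smoothable component of the Hilbert scheme of points and for the variety of limits of Cartan subalgebras of $\mathfrak{gl}_n$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{unit tensor} of size $n$ is
\[\sum_{i=1}^n e_i\otimes e_i\otimes e_i\in\C^n\otimes\C^n\otimes\C^n.\]
The closure of its $\GL_n^3$-orbit consists of the tensors of border rank at most $n$. The complement of the orbit in this closure is the \emph{boundary}. One reaches it by letting two summands collide, as in
\[\lim_{t\to0}\frac{(e_1+te_2)^{\otimes3}-e_1^{\otimes3}}{t}=e_2\otimes e_1\otimes e_1+e_1\otimes e_2\otimes e_1+e_1\otimes e_1\otimes e_2,\]
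and the tensors obtained in this way are dense in one irreducible component of the boundary.

The unit tensor is also the multiplication table of the algebra $\C^n$, and the limit above replaces two points by a double point. The same degeneration gives a boundary divisor in the smoothable component of the Hilbert scheme of $n$ points, and in the closure of the set of Cartan subalgebras of $\mathfrak{gl}_n$. For points in the plane there is no other boundary divisor \cite{fogarty}.

In this paper we decide whether this component is the only one in general and, if not, whether the number of components is at least moderate, say polynomial in $n$. Both answers are negative. We prove that \emph{for all large $n$, each of the three boundaries has at least $n^{cn}$ irreducible components}, with $c=10^{-7}$ (Theorem \ref{TH: main}). We do not classify the components, and we do not find the least $n$ for which there are two.

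Describing the boundary of an orbit closure is a basic problem of geometric complexity theory \cite{blmw,bi11,bi17}, because its components are where regular functions on the orbit can have poles. For the $3\times3$ determinant there are exactly two components \cite{hl}. Tensors of minimal border rank are studied in \cite{bl,lm,jlp}; the first of these papers relates them to smoothable algebras. The limits of Cartan subalgebras are studied by Iliev and Manivel \cite{im}, who describe the orbit of codimension one, and by Charbonnel and Zaiter \cite{cz}. We recall from the latter paper a description of the boundary in terms of roots. We have not rechecked its exact form, but our theorem shows that for large $n$ no description of that kind is complete. We know of no earlier example of a second component for any of the three varieties.

The construction goes as follows. We place $n$ points on an arrangement of linear spaces whose intersections are prescribed by a graph, and we let all of them fall into the origin. The limit is a local algebra from which the graph can be read off. The main step is to show that, to first order, this algebra also determines the points, up to a triangular substitution of the variables and one scaling. The substitutions are recovered by re-embedding the algebra. So only one parameter is lost in the limit, and the limits fill a divisor.

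Several ingredients are familiar. Mumford \cite{mumford} and Pinkham \cite{pinkham} found curve singularities, among them cones over finite sets, whose deformations stay singular. Together with the theorem of Bourqui and Sebag on smooth arcs \cite{bs}, such examples suggest that further divisors should exist. Initial ideals of point configurations are used to study smoothability in \cite{ev}, and the grading of the tangent space to the Hilbert scheme is used in \cite{jelisiejew}. Our proof does not depend on the results of these papers.

Two consequences are recorded along with the theorem. The variety of tensors of border rank at most $n$ contains hypersurfaces whose general member has rank at least $2n-2$, and the class group of the normalized smoothable component has superexponential rank.

Section \ref{SECTION: motivation} reduces the problem to a count of parameters for algebras and illustrates it. The algebras are defined in Section \ref{SECTION: algebras}, and in Section \ref{SECTION: divisors} we prove that they form divisors. Section \ref{SECTION: computational} explains how to write them down.

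\section{Motivation and example}\label{SECTION: motivation}

We work over $\C$. All algebras are commutative and associative and have a unit. We identify tensors with bilinear maps $\C^n\times\C^n\to\C^n$, and we assume $n\geq2$.

\begin{definition}
Among the bilinear maps that make $\C^n$ an algebra, the reduced ones form an open $\GL_n$-orbit of dimension $n^2$. Let $\Sm_n$ be its closure in the variety of algebra structures. Its members are called \emph{smoothable}. A \emph{boundary family} is an irreducible, constructible, $\GL_n$-stable subset of $\Sm_n$ of dimension $n^2-1$ that consists of nonreduced algebras.
\end{definition}

\begin{definition}\label{DEF: three varieties}
We consider the following varieties.
\begin{enumerate}
\item $\Sigma_n$ is the closure of the orbit of the unit tensor. It has dimension $3n^2-2n$.
\item $H_{n,N}$, for $N\geq n-1$, is the closure in $\Hilb^n(\A^N)$ of the set of reduced subschemes. It has dimension $nN$.
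\item $\Red_n$ is the closure, in the Grassmannian of $n$-planes in $\mathfrak{gl}_n$, of the conjugates of the algebra of diagonal matrices. It has dimension $n^2-n$.
\end{enumerate}
In each case the \emph{boundary} is the complement of the open set whose closure was taken.
\end{definition}

\begin{example}
The automorphism group of $\C[\varepsilon]/(\varepsilon^2)\times\C^{n-2}$ has dimension one. Hence the orbit of this algebra is a boundary family. It corresponds to the component described in the introduction.
\end{example}

The next lemma collects standard comparisons; see \cite{albert} for isotopies and \cite{poonen} for the Hilbert scheme.

\begin{lemma}\label{LEMMA: transfer}
A boundary family determines an irreducible component of the boundary of each variety in Definition \ref{DEF: three varieties}. Disjoint families determine different components.
\end{lemma}

\begin{proof}
Let $\mB$ be a boundary family. In each case we construct from $\mB$ an irreducible constructible set of codimension at most one, whose members determine the algebra up to isomorphism. This set then lies in the boundary, so its closure is a component. The last claim follows because two disjoint constructible sets cannot be dense in the same irreducible variety.

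For $\Sigma_n$, take the tensors $T(x,y)=\mu(gx,hy)$ with $g,h\in\GL_n$ and $\mu\in\mB$. If $1$ is the unit of $\mu$, then $g=T(\cdot,h^{-1}1)$ and $h=T(g^{-1}1,\cdot)$. So $T$ and two vectors determine $(g,h,\mu)$, and our set has dimension at least $2n^2+(n^2-1)-2n$. Suppose now that an algebra structure $\mu'$ with unit $1'$ satisfies $\mu'(x,y)=\mu(gx,hy)$. Write the product $\mu$ by juxtaposition and put $a=g1'$, $b=h1'$. Then $(gx)b=x$ and $a(hy)=y$, so $a,b$ are invertible and $\mu'(x,y)=xy/(ab)$. Therefore $x\mapsto x/(ab)$ is an isomorphism from $\mu'$ to $\mu$.

For $H_{n,N}$, take the subschemes defined by the pairs $(\mu,v)$, where $\mu\in\mB$ and $v\in(\C^n)^N$ generates the algebra. These pairs form an irreducible set of dimension $n^2-1+nN$, and the fibres of the map to the Hilbert scheme are free $\GL_n$-orbits.

For $\Red_n$, send $\mu$ to its space of multiplication operators, which is an algebra isomorphic to $(\C^n,\mu)$. This space and the unit vector determine $\mu$, so the fibres have dimension at most $n$.
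\end{proof}

\begin{remark}\label{REM: two counts}
We will use two more counts of the same kind.
\begin{enumerate}
\item[(i)] Suppose a set of algebra structures is $\GL_n$-stable and contains the coordinate rings of a family of dimension $nd-1$ in $\Hilb^n(\A^d)$. Then it has dimension at least $n^2-1$. Indeed, the pairs $(\mu,v)$ over the family depend on $nd-1+n^2$ parameters, and $v$ accounts for at most $nd$.
\item[(ii)] If $\mB\subset\Sm_{n-1}$ is a boundary family of local algebras, then the algebras $A\times\C$ with $A\in\mB$ form a boundary family in $\Sm_n$. The splitting of $\C^n$ adds $2(n-1)$ parameters and the product on the line adds one.
\end{enumerate}
\end{remark}

\begin{example}
Take general points $p_1,\ldots,p_n\in\A^d$, where $d+1<n<\binom{d+2}{2}$. The limit of the scheme $\{tp_1,\ldots,tp_n\}$ for $t\to0$ is supported at the origin and has Hilbert function $(1,d,n-d-1)$. It does not change if the points are translated or scaled, so it depends on at most $nd-d-1$ parameters. Translating the limit itself restores $d$ of them. We therefore get a divisor precisely when nothing else is lost.
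\end{example}

This example only serves as a guide. We will modify it in two ways: extra variables of higher weight make the loss of parameters easy to control, and an arrangement of linear spaces provides a discrete invariant.

\section{Graph algebras}\label{SECTION: algebras}

\begin{definition}
A simple graph $G$ with $k\geq4$ vertices is \emph{admissible} if all degrees are at most $5$ and $G$ stays connected when at most two vertices are deleted.

Given $G$, introduce variables $z_1,\ldots,z_5$, three \emph{private variables} for each vertex, and one \emph{edge variable} for each edge. Private variables and edge variables are called \emph{$x$-variables}. The \emph{facet} of a vertex is the coordinate subspace whose coordinates are the $z_j$, the private variables of the vertex, and the variables of the edges at the vertex. Let $X$ be the union of the facets, $I_X$ its ideal and $S$ its graded coordinate ring. We write $Z$ for the span of the $z_j$.
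\end{definition}

\begin{remark}\label{REM: arrangement}
The following facts are elementary.
\begin{enumerate}
\item[(i)] A facet has dimension at most $13$. Two facets meet in dimension $6$ if their vertices are adjacent, and in the five-dimensional $z$-space otherwise. So $X$ determines $G$.
\item[(ii)] The \emph{face monomials}, which involve only coordinates of a single facet, form a basis of $S$. No nonzero element of $Z$ is a zero divisor in $S$.
\item[(iii)] The quadratic part $I_{X,2}$ is spanned by the products of two $x$-variables that share no facet. The ideal $I_X$ is generated in degrees at most $3$, because edges that meet pairwise form a star or a triangle.
\item[(iv)] Polynomials of degree at most $m$ on some of the facets, agreeing on pairwise intersections, are the restrictions of an element of $S_{\leq m}$. This is checked monomial by monomial.
\end{enumerate}
\end{remark}

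Fix an admissible $G$ and an even $n\geq1200000\,k$. Divide $\{1,\ldots,n\}$ into pairs, called \emph{blocks}, and assign the blocks to the facets so that each facet gets at least $600000$. For each block $b$ introduce a variable $y_b$ of weight $4$. All other variables have weight $1$. Let $P$ be the polynomial ring in all the variables, graded by weight, and let $d$ be the number of variables. Modulo $I_X$ we have $P_{\leq4}=S_{\leq4}\oplus\langle y_b\rangle$.

\begin{definition}
A \emph{configuration} $\Gamma$ is a list of $n$ points of $\A^d$, each of which projects into the facet of its block when the $y$-coordinates are dropped. Let $O=\C^n$ be the algebra of functions on the list, and let
\[\ev\colon P\to O,\qquad W=\ev(P_{\leq4})\]
be the evaluation map and the image of $P_{\leq4}$. We call $\Gamma$ \emph{good} if $\ev$ is injective on $S_{\leq5}\oplus\langle y_b\rangle$ and $\ev(P_{\leq5})=O$.
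\end{definition}

The good configurations form an open subset $\Omega$ of an affine space. We will see in Section \ref{SECTION: divisors} that it is not empty. Put $D=O^d$. We regard $\delta\in D$ as the derivation $P\to O$ over $\ev$ with prescribed values $\delta v$ on the variables.

\begin{definition}\label{DEF: graph algebra}
For $\Gamma\in\Omega$ and $\delta\in D$, let $I(\Gamma,\delta)$ be the space of all $f=\sum f_j\in P$, with $f_j\in P_j$, such that
\[f_0,\ldots,f_4\in I_X\qquad\mbox{and}\qquad \ev f_5+\delta f_2\in W.\]
The quotient $A(\Gamma,\delta)=P/I(\Gamma,\delta)$ is called a \emph{graph algebra} of $G$.
\end{definition}

\begin{lemma}\label{LEMMA: smoothable}
The space $I=I(\Gamma,\delta)$ is an ideal, and $A(\Gamma,\delta)$ is a smoothable local algebra of dimension $n$.
\end{lemma}

\begin{proof}
Take the face monomials of degree at most $4$ and the $y_b$, and add elements of $P_5$ to obtain homogeneous polynomials $m_1,\ldots,m_n$ whose evaluations are a basis of $O$. By definition of $I$ we have $P=I\oplus\langle m_i\rangle$.

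Define a ring homomorphism $\phi\colon P\to O[[t]]$ on the variables by $\phi(v)=t^{\wt v}(\ev v+t^3\delta v)$. For $f\in P_j$,
\begin{equation}\label{EQ: arc}
\phi(f)\equiv t^j(\ev f+t^3\delta f)\pmod{t^{j+6}}.
\end{equation}
Let $\mR$ be the $\C[[t]]$-span of the $\phi(m_i)$. Since $t^{5-\wt m_i}\phi(m_i)\equiv t^5\ev m_i$ modulo $t^6$, the module $\mR$ is free of rank $n$, it contains $t^5O[[t]]$, and
\[t\mR\supset t^5W+t^6O[[t]].\]
For $f\in I$, equation \eqref{EQ: arc} gives $\phi(f)\equiv t^5(\ev f_5+\delta f_2)$ modulo $t^6$, so $\phi(f)\in t\mR$. Thus $\mR$ contains $\phi(P)$ and is a $\C[[t]]$-algebra. The map $P\to\mR/t\mR$ is onto and its kernel contains $I$. By dimension, the kernel equals $I$. The generic fibre of $\mR$ is $\C((t))^n$, so $P/I$ is smoothable. It is local because $P_{\geq6}\subset I$.
\end{proof}

\begin{lemma}\label{LEMMA: graph is determined}
A graph algebra determines $G$ up to isomorphism.
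\end{lemma}

\begin{proof}
Let $\m$ be the maximal ideal of $A=A(\Gamma,\delta)$ and let $J$ be the image of $P_{\geq4}$. Then $A/J=S/S_{\geq4}$ and $\m^2J=0$. An element outside $J$ is represented by a polynomial $f$ whose lowest component $f_j$ is a nonzero combination of face monomials, with $j\leq3$. If $j\leq2$, then $z_1^2f_j\notin I_X$. If $j=3$, then $\ev(z_1^2f_j)\notin W$ because $\Gamma$ is good. In both cases $z_1^2f\notin I(\Gamma,\delta)$. Hence $J$ is the annihilator of $\m^2$.

So $A$ determines $S/S_{\geq4}$. By Remark \ref{REM: arrangement} this determines $X$ up to a linear change of coordinates, and then $G$.
\end{proof}

\section{Graph divisors}\label{SECTION: divisors}

We now show that the graph algebras of $G$ form a boundary family. It suffices to compute a derivative at one configuration, and we choose one of a convenient shape.

\begin{definition}
For each block $b$ choose two points $p_b,q_b$ of its facet and a number $\beta_b\neq0$. Let $y_b$ take the value $1$ at the first point of the block, $\beta_b$ at the second, and $0$ at all other points. We call this a \emph{block configuration}.

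Write $e_b=\ev y_b$, let $Y$ be the span of the $e_b$, and let $O_b\subset O$ be the space of functions supported on $b$. Put
\[\Delta_b(a)=\beta_b\,a(p_b)-a(q_b),\]
so that $Y$ is the common kernel of the $\Delta_b$. Let $Z_b\subset Z$ be the space of forms that vanish at $p_b$ and $q_b$. For a point $p$, let $J(p)$ be the space of functionals on $\C[z]_{\leq5}$ spanned by the value and the first partial derivatives at the $z$-coordinates of $p$.
\end{definition}

For three points with distinct $z$-coordinates, the sum of the spaces $J(p)$ is direct. To separate one of them, multiply the polynomials of degree at most one by the squares of two affine functions, one vanishing at each of the other points and neither at the given one.

\begin{lemma}\label{LEMMA: general position}
For a general block configuration we have $\dim Z_b=3$, $Ze_b=O_b$ and $\sum_bZ_b=Z$, and the following statements hold for every facet $F$.
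\begin{enumerate}
\item[(i)] If $r\in\C[F]_{\leq5}$ and $\Delta_b(r)=0$ for all but at most two blocks of $F$, then $r=0$.
\item[(ii)] Let $\ell_1,\ell_2,\ell_3$ be the private variables of $F$, or a basis of $Z_b$ for some block $b$ of any facet. Let $a\in O$ and $r_1,r_2,r_3\in\C[F]_{\leq4}$ satisfy $\Delta_c(\ell_ja)=\Delta_c(r_j)$ for all $j$ and all blocks $c$ of $F$, except $b$ in the second case. Then $r_j=\ell_jh$ for some $h\in\C[F]_{\leq3}$, and $a=h$ on these blocks.
\item[(iii)] Let $r\colon\C[z]_{\leq5}\to\C[F]_{\leq4}$ be linear. If the functional $g\mapsto\Delta_b(r(g))$ lies in $J(p_b)+J(q_b)$ for every block $b$ of $F$, then
\[r(g)=r(1)g+\sum_j\bigl(r(z_j)-r(1)z_j\bigr)\frac{\partial g}{\partial z_j}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first three assertions are clear. For the others we use the following observation. Let linear maps on a finite-dimensional space $V$ depend regularly on a point of an irreducible variety. Then the common kernel of $\dim V$ or more general members is the common kernel of all members. Indeed, as long as it is larger, a further member lowers its dimension, and having the least dimension is an open condition. In our case the parameter is $(p,q,\beta)$, and the spaces $V$ have dimensions at most
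\[\tbinom{18}{5}=8568,\qquad3\tbinom{17}{4}=7140,\qquad\tbinom{10}{5}\tbinom{17}{4}=599760.\]
So every facet has enough blocks.

(i) We may assume that $\beta r(p)=r(q)$ for all $p,q,\beta$, which forces $r=0$.

(ii) If $\ell$ depends on $b$, fix that block first. At a block $(p,q,\beta)$ the hypothesis is the equation
\begin{equation}\label{EQ: division}
\beta a(p)\ell(p)-a(q)\ell(q)=\beta r(p)-r(q)
\end{equation}
in $\C^3$. It implies $\det(\ell(p),\ell(q),\beta r(p)-r(q))=0$, a linear condition on $r$, which we may assume for all $p,q,\beta$. Take the coefficient of $\beta$ and let $\ell(q)$ range over $\C^3$. We get $\ell_ir_j=\ell_jr_i$, hence $r_j=\ell_jh$. Since $\ell(p)$ and $\ell(q)$ are independent at a general block, \eqref{EQ: division} gives $a=h$ at both of its points.

(iii) Write $r_p$ for the functional $g\mapsto r(g)(p)$. Where $p$ and $q$ have distinct $z$-coordinates, the condition $\beta r_p-r_q\in J(p)+J(q)$ is the vanishing of a wedge product, so the observation applies. Varying $\beta$ gives $r_p\in J(p)+J(q)$, and two choices of $q$ give $r_p\in J(p)$. An element of $J(p)$ is determined by its values on $1,z_1,\ldots,z_5$. This yields the formula.
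\end{proof}

From now on $\Gamma$ is a block configuration with these properties. It is good, by (i) and because $Ze_b=O_b$. In particular $W=\ev(S_{\leq4})\oplus Y$.

\begin{lemma}\label{LEMMA: colon}
Let $a\in O$. If $Z_ba\subset W+O_b$, then $a\in\ev(S_{\leq3})+O_b$. If $Za\subset W$, then $a\in\ev(S_{\leq3})$.
\end{lemma}

\begin{proof}
For a basis $\ell_j$ of $Z_b$, write $\ell_ja\equiv\ev r_j$ modulo $Y+O_b$, with $r_j\in S_{\leq4}$. By Lemma \ref{LEMMA: general position}(ii), on each facet $F$ we have $r_j=\ell_jh_F$, and $a=h_F$ outside $b$. The form $\ell_1$ is nonzero on every intersection of facets. So the $h_F$ agree on the intersections and come from some $h\in S_{\leq3}$.

For the second claim, apply the first to two different blocks. The two polynomials obtained coincide by Lemma \ref{LEMMA: general position}(i), so $a=\ev h$ everywhere.
\end{proof}

\begin{definition}
A derivation $\delta\in D$ is \emph{tangential} if, for every $x$-variable, $\delta x$ vanishes at all points assigned to facets of which $x$ is not a coordinate. The tangential derivations form the tangent space $D_0$ of $\Omega$ at $\Gamma$.

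Let $\Theta$ be the space of derivations $\theta\colon P\to P/I_XP$ that send every variable into $S_{\leq3}$. Evaluation embeds $\Theta$ in $D$, and we put $\Theta_0=\Theta\cap D_0$. Let $U\subset\Theta_0$ consist of those $\theta$ that kill the $x$-variables and send the $z_j$ to constants. They lower weights, so they are infinitesimal triangular substitutions. Finally $E\in D_0$ is the \emph{scaling} $v\mapsto(\wt v)\ev v$.
\end{definition}

The first of our two uniqueness statements concerns the directions normal to $X$.

\begin{lemma}\label{LEMMA: normal}
If $\delta\in D$ and $\delta(I_{X,2})\subset W$, then $\delta\in D_0+\Theta$.
\end{lemma}

\begin{proof}
Fix an $x$-variable $x$. For each $x'$ sharing no facet with $x$, write
\[x'\delta x+x\delta x'\equiv\ev r_{x'}\pmod Y,\qquad r_{x'}\in S_{\leq4}.\]
Let $F$ be a facet of which $x$ is not a coordinate. The term $x\delta x'$ vanishes on the blocks of $F$. Let $x'$ run through the private variables of $F$. By Lemma \ref{LEMMA: general position}(ii), $\delta x=h_F$ on these blocks, with $h_F\in\C[F]_{\leq3}$.

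Suppose two such facets $F,F'$ have a common edge variable $v$. Then $v$ shares no facet with $x$. By Lemma \ref{LEMMA: general position}(i), $r_v$ restricts to $vh_F$ on $F$ and to $vh_{F'}$ on $F'$. So $h_F=h_{F'}$ on $F\cap F'$. The facets under consideration are the vertices of $G$ with one or two deleted, so they form a connected graph. It follows that all the $h_F$ also agree on the $z$-space. They therefore come from some $h\in S_{\leq3}$, and we set $\theta x=h$.

Do this for every $x$, and let $\theta$ kill the other variables. Then $\theta\in\Theta$ and $\delta-\theta$ is tangential.
\end{proof}

The second says that, to first order, the limit determines the points up to a triangular substitution and a scaling.

\begin{theorem}\label{TH: uniqueness}
Let $\delta\in D_0$, and suppose that $\delta f\in W$ for all $f\in P_{\leq5}$ with $\ev f=0$. Then $\delta\in U+\C E$.
\end{theorem}

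\begin{proof}
The hypothesis means that there is a linear map $L\colon O\to O/W$ with
\[L(\ev f)=\delta f\bmod W\qquad(f\in P_{\leq5}).\]
Elements of $U$ satisfy it with $L=0$, and $E$ satisfies it with $L(a)=5a$. So we may subtract these from $\delta$ as we go.

For $\ell\in Z_b$ we have $\ev(\ell y_b)=0$, hence $\ell\,\delta y_b+e_b\,\delta\ell\in W$. By Lemma \ref{LEMMA: colon}, $\delta y_b\in\ev(S_{\leq3})+O_b$. After subtracting an element of $U$ we have $\delta y_b\in O_b$ for all $b$. Now $L(ze_b)$ is represented by $z\,\delta y_b+e_b\,\delta z\in O_b$ for all $z\in Z$, and $Ze_b=O_b$. So $L$ lifts to a map $\tilde L\colon O\to O$ that preserves each $O_b$.

For $g\in\C[z]_{\leq5}$ define $r(g)\in S_{\leq4}$ by $\delta g-\tilde L(\ev g)\equiv\ev r(g)$ modulo $Y$. Then
\begin{equation}\label{EQ: jets}
\Delta_b(\delta g)-\Delta_b(\tilde L(\ev g))=\Delta_b(r(g)).
\end{equation}
As a function of $g$, the left side lies in $J(p_b)+J(q_b)$. Lemma \ref{LEMMA: general position}(iii), applied to every facet, gives
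\[r(g)=\sum_j\theta_j\frac{\partial g}{\partial z_j}-hg\]
for certain $\theta_j,h\in S$. In particular $z_j^{m-1}(m\theta_j-hz_j)\in S_{\leq4}$ for $m=4,5$. Thus $5\theta_j-hz_j\in\C$ and $4\theta_j-hz_j\in S_{\leq1}$. Eliminating $\theta_j$ gives $hz_j\in S_{\leq1}$. So $h$ is a constant, and $\theta_j=\frac h5z_j+c_j$ with $c_j\in\C$.

Compare the coefficients of the derivatives and of the values in \eqref{EQ: jets}. We find $\delta z_j=\ev\theta_j$, and $\tilde L(a)\equiv ha$ modulo $Y$. After subtracting $\frac h5E$ and an element of $U$ we therefore have
\[\delta z_j=0,\qquad\delta(P_{\leq5})\subset W.\]

For every variable $v$ it follows that $Z\,\delta v\subset W$. By Lemma \ref{LEMMA: colon}, $\delta v=\ev g_v$ with $g_v\in S_{\leq3}$. Let $x$ be an $x$-variable and suppose that $g_x$ has degree $m\geq1$. Then $z_1^{5-m}x\in P_{\leq5}$, so $\ev(z_1^{5-m}g_x)\in W$. This is impossible, since $z_1^{5-m}g_x$ has degree $5$ and $\Gamma$ is good. So $g_x$ is a constant, and it is zero because $\delta$ is tangential. Hence $\delta\in U$.
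\end{proof}

\begin{theorem}\label{TH: boundary family}
The algebra structures isomorphic to a graph algebra of $G$ form a boundary family $\mB_G\subset\Sm_n$.
\end{theorem}

\begin{proof}
The graph algebras are the fibres of a vector bundle over $\Omega\times D$, and $\mB_G$ is the image of its frame bundle. So $\mB_G$ is irreducible, constructible and $\GL_n$-stable. By Lemma \ref{LEMMA: smoothable} it consists of smoothable nonreduced algebras, so its dimension is at most $n^2-1$. By Remark \ref{REM: two counts}(i), it remains to find a family of dimension at least $nd-1$ in $\Hilb^n(\A^d)$.

Let $\Psi(\Gamma',\delta,\theta)$ be the kernel of the homomorphism $P\to A(\Gamma',\delta)$ given by $v\mapsto v+\theta v$, where $\theta v$ is written in face monomials. Near the point $(\Gamma,0,0)$ of $\Omega\times D\times\Theta$ this homomorphism is onto, and $\Psi$ is a morphism to $\Hilb^n(\A^d)$. We bound the rank of its derivative at that point.

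The ideal $I=I(\Gamma,0)$ is homogeneous, and $A=P/I$ has
\[A_{\leq4}=S_{\leq4}\oplus\langle y_b\rangle,\qquad A_5=O/W.\]
The tangent space of the Hilbert scheme is the graded space $\Hom_P(I,A)$. Up to sign, the three partial derivatives of $\Psi$ are as follows.
\begin{itemize}
\item A vector $\gamma\in D_0$ gives a map of degree $0$ that kills $I_X$. If $f\in P_{\leq5}$ and $\ev f=0$, it sends $f_5\in I$ to $\gamma f\bmod W$. Indeed, $f+\varepsilon g$ vanishes on $\Gamma+\varepsilon\gamma$ exactly when $\ev g=-\gamma f$.
\item A vector $\delta\in D$ gives a map that sends $q\in I_{X,2}$ to $\delta q\bmod W$.
\item A vector $\theta\in\Theta$ gives the map $f\mapsto\theta f$.
\end{itemize}
Choose a complement $D_0'$ of $U+\C E$ in $D_0$, a complement $\Theta'$ of $\Theta_0$ in $\Theta$, and a complement $D'$ of $D_0+\Theta$ in $D$. Then
\[D=\C E\oplus D_0'\oplus D'\oplus\Theta'\oplus U.\]
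So $D_0'\times D'\times(\Theta'\oplus U)$ has dimension $nd-1$. We claim that the derivative is injective on it.

Let $(\gamma,\delta,\theta)$ be in the kernel, and evaluate its image on $q\in I_{X,2}$. The three contributions lie in $0$, in $A_5$ and in $S_{\leq4}$. Hence $\delta q\in W$ and $\theta q=0$. The first relation gives $\delta=0$, by Lemma \ref{LEMMA: normal}. For the second, let $F$ be a facet of which $x$ is not a coordinate, and take $q=xx'$ with $x'$ private to $F$. We get $\theta x=0$ on $F$. So $\theta$ is tangential, which means $\theta\in U$.

The image of $\theta$ now has only components of negative degree, while that of $\gamma$ has degree $0$. So both vanish, and $\gamma=0$ by Theorem \ref{TH: uniqueness}. Finally, for $\ell\in Z_b$ we have $\ell y_b\in I$, whence
\[(\theta\ell)y_b+\ell\,\theta y_b=0\quad\mbox{in }S_{\leq4}\oplus\langle y_b\rangle.\]
Thus $\theta\ell=0$ and $\theta y_b=0$. Since the $Z_b$ span $Z$, we conclude that $\theta=0$.
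\end{proof}

It remains to count graphs.

\begin{lemma}\label{LEMMA: graphs}
For $s\geq2$ and $k=2s+4$ there are at least $s!/(k\,5^k)$ pairwise nonisomorphic admissible graphs with $k$ vertices.
\end{lemma}

\begin{proof}
On the vertex set $\Z/k\Z$, join each $i$ to $i\pm1$ and $i\pm2$. Then add a perfect matching between $\{1,\ldots,s\}$ and $\{s+3,\ldots,2s+2\}$. This gives $s!$ distinct simple graphs with degrees at most $5$. If at most two vertices are deleted, then cyclically consecutive survivors are still adjacent, with at most one exception. So all these graphs are admissible.

An isomorphism from one of them to a fixed graph takes $1,2,\ldots,k$ to a path, and this path determines the labelled graph. There are at most $k\,5^k$ such paths.
\end{proof}

We have arrived at the result announced in the introduction.

\begin{theorem}\label{TH: main}
Let $c=10^{-7}$. For all sufficiently large $n$, the boundary of each of $\Sigma_n$, $H_{n,N}$ (for $N\geq n-1$) and $\Red_n$ has at least $n^{cn}$ irreducible components of codimension one.
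\end{theorem}

\begin{proof}
Put $k=2\lfloor n/2400000\rfloor$ and $s=k/2-2$. For even $n$, Theorem \ref{TH: boundary family} gives a boundary family for each admissible graph with $k$ vertices. For odd $n$, apply it to $n-1$ and use Remark \ref{REM: two counts}(ii). By Lemma \ref{LEMMA: graph is determined}, nonisomorphic graphs give disjoint families. Lemmas \ref{LEMMA: transfer} and \ref{LEMMA: graphs} then give at least $s!/(k\,5^k)$ components. The logarithm of this number is $(1+o(1))\,n\log n/2400000$.
\end{proof}

\begin{corollary}
For large $n$, the variety $\Sigma_n$ contains at least $n^{cn}$ irreducible hypersurfaces whose general member has tensor rank at least $2n-2$.
\end{corollary}

\begin{proof}
By the theorem of Alder and Strassen \cite{as}, the multiplication tensor of an $n$-dimensional algebra with $m$ maximal ideals has rank at least $2n-m$. Our algebras have $m\leq2$.
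\end{proof}

\begin{corollary}
For large $n$ and $N\geq n-1$, the divisor class group of the normalization of $H_{n,N}$ has rank at least $n^{cn}$.
\end{corollary}

\begin{proof}
The set of reduced subschemes is smooth. It is a finite quotient of an affine space with a subset of codimension at least two removed, so its only units are constants. Hence the prime divisors of the normalization that lie over the boundary are independent in the class group. There is at least one over each component in Theorem \ref{TH: main}.
\end{proof}

\section{Computational aspects}\label{SECTION: computational}

The tensors on the new components are explicit. Most of the conditions of Lemma \ref{LEMMA: general position} are needed only for the proof: every good configuration gives a point of $\mB_G$. Goodness amounts to two rank conditions, and a general block configuration with integer coordinates satisfies them. Since $I(\Gamma,\delta)$ contains $P_{\geq6}$, the multiplication table is found by linear algebra in $P_{\leq5}$. The arc in the proof of Lemma \ref{LEMMA: smoothable} exhibits it as a limit of unit tensors.

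The construction can also be inverted on $\mB_G$. One divides the algebra by the annihilator of $\m^2$, reads off the quadratic and cubic relations, and decomposes the resulting arrangement into its facets.

We have made no attempt to optimize the number of blocks per facet, and the tensors are far too large for experiments. Also, graph algebras are not Gorenstein, since their socle contains $O/W$. So the construction does not answer the corresponding question for sums of powers of linear forms.

The steps are collected below.

\begin{algorithmic}
 \REQUIRE{An admissible graph $G$ with $k$ vertices, and an even $n\geq1200000\,k$.}
 \ENSURE{A rational tensor on the boundary component of $\Sigma_n$ attached to $G$.}
 \STATE Form the facets, and assign at least $600000$ blocks to each;
 \REPEAT
   \STATE Choose integer points $p_b,q_b$ and nonzero integers $\beta_b$;
 \UNTIL{the block configuration $\Gamma$ is good}
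 \STATE Choose $\delta\in D$ with integer entries;
 \STATE Compute $I(\Gamma,\delta)$ modulo $P_{\geq6}$ from Definition \ref{DEF: graph algebra};
 \STATE Choose polynomials $m_1,\ldots,m_n$ that span a complement of $I(\Gamma,\delta)$;
 \STATE Return the coefficients of the products $m_im_j$ in this basis of the quotient.
\end{algorithmic}

\end{document}
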